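# Graded Lie algebras and multiplicity one

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $F$ be a local field of characteristic $\ne2$ and let $(G,H)$ be one of the symmetric pairs

$$\text{(C)}\quad\big(Sp_{2n+2m}(F),\ Sp_{2n}(F)\times Sp_{2m}(F)\big),\qquad\qquad \text{(D)}\quad\big(O_{n,n}(F),\ GL_n(F)\big).$$

We consider the problem of bounding the number of $H$-invariant linear forms on an irreducible representation of $G$. Representations are smooth and admissible. If $F$ is archimedean, they are Casselman–Wallach representations and linear forms are continuous. Our aim is to prove the following result.

**Theorem.** *For any irreducible representation $\pi$ of $G$ we have $\dim\operatorname{Hom}_H(\pi,\mathbf C)\le1$.*

There is no restriction on $n$, $m$ or the residue characteristic. The same bound for $SO_{n,n}(F)$ follows by restriction.

The corresponding result for $(GL_{n+m},GL_n\times GL_m)$ is due to Jacquet and Rallis [JR] and, for archimedean $F$, to Aizenbud and Gourevitch [AG1]. In [AG1] such results are reduced to a property of distributions on a $\mathbf Z/2$-graded Lie algebra, called regularity, and all symmetric pairs are conjectured to be regular. Many pairs are treated in [AG2], [A], and the pair $(Sp_{4n}(F),Sp_{2n}(E))$ with $E/F$ quadratic is treated in [Z].

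To my knowledge the families (C), (D) were open over $\mathbf R$ and over non-archimedean fields, outside small ranks. Over $\mathbf C$ they belong to van Dijk's conjecture, for which see [Ru], and no priority is claimed in that case. We prove the required statements about distributions in 4.1 and 4.7. Non-split forms and exceptional pairs are not treated.

The difficulty is that the relevant involution moves some nilpotent orbits which carry invariant measures, so the orbits cannot be handled one at a time. We use instead the idea behind Lusztig's algorithm for graded Lie algebras [L]. There the orbits are replaced by objects induced from parabolic subgroups, which are related to the orbits by a triangular matrix [L, 2.15, 2.16]. One then computes in the span of the induced objects modulo their relations, a space which generalizes the plus part of a quantized enveloping algebra [L, 4.7].

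We carry this out over the residue field of $F$. An invariant distribution on the nilpotent cone becomes a linear form on a Hall algebra which kills a left ideal and a right ideal. A PBW decomposition shows that every such form has the required symmetry.

Several other ingredients have precedents. Test functions lifted from the residue field are used in [BM], [D]. Hall algebras of cyclic quivers are studied in [Ri], and their action on self-dual representations in [E], [Y]. The relations in 2.2 and their use in 2.3 are modelled on the algebraic Bethe ansatz. The construction in 4.6 is a form of the column removal of [KP]. The Gaussian argument in 4.7 is in the tradition of [H]; as I recall, Przebinda used a related argument for orthogonal groups.

Section 1 contains the statement about the Hall algebra, which rests on two lemmas proved in Section 2. Section 3 collects the linear algebra. Section 4 treats invariant distributions, and Section 5 deduces the theorem.

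*Notation.* The adjoint of an operator $x$ with respect to a bilinear form is $x^*$. For a totally disconnected locally compact space $Z$, let $\mathcal S(Z)$ be the space of locally constant functions with compact support. A distribution on $Z$ is a linear form on $\mathcal S(Z)$.

## 1. A Hall algebra

**1.1.** Let $k$ be a field. A *module* is a finite dimensional $\mathbf Z/2$-graded $k$-vector space $M=M_0\oplus M_1$ with an endomorphism $X$ of degree $1$. Submodules and homomorphisms are graded. Let $M^*$ be the dual module, with $(M^*)_i=(M_i)^*$. Let $\sigma M$ be $M$ with the two degrees interchanged.

A nilpotent module is a direct sum of *chains* $E(i,l)=k[X]/(X^l)$, where the generator has degree $i$. We have $E(i,l)^*\cong E(i+l-1,l)$.

Let $r_{ij}(M)$ be the rank of $X^j$ on $M_i$, for $j\ge0$. These numbers determine a nilpotent module up to isomorphism. We set $\rho(M)=\sum r_{ij}(M)$. For a submodule $P\subset M$ we have

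$$r_{ij}(M)\ge r_{ij}(P)+r_{ij}(M/P).\tag{a}$$

**1.2.** Until the end of Section 2 we assume that $k$ has $q<\infty$ elements, and we set $t=q^{-1}$. Let $\mathbf H$ be the space of finitely supported complex functions on the set of isomorphism classes of nilpotent modules. It is an associative algebra for the product

$$(uu')(M)=\sum_{P\subset M}u(M/P)\,u'(P),$$

graded by $(\dim M_0,\dim M_1)$. By *degree* we mean total dimension. Let $\mathbf H^0$ be the part where $\dim M_0=\dim M_1$.

Duality gives an antiautomorphism $u\mapsto u^*$ of $\mathbf H$, and $\sigma$ gives an automorphism. Their composition is an antiinvolution $\tau$.

Let $[M]$ be $|\operatorname{Aut}M|$ times the characteristic function of $M$. For $j\ge0$ we set

$$a_j=[E(0,2j)],\quad d_j=[E(1,2j)],\quad b_j=[E(0,2j+1)],\quad c_j=[E(1,2j+1)],\quad\theta_j=a_j-d_j.$$

Thus $a_0=d_0=1$. The map $*$ fixes $b_j,c_j$ and interchanges $a_j,d_j$. The map $\tau$ fixes $a_j,d_j$ and interchanges $b_j,c_j$.

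**1.3.** Let $\mathbf E$ be the subalgebra generated by all $a_j,d_j$. Let $\mathbf B_m$ be the span of the products of $m$ elements $b_j$. We set

$$\Delta_m=\mathbf B_m\mathbf E,\qquad \mathbf F^m=\sum_{j\ge m}\mathbf B_j\,\mathbf E\,\tau(\mathbf B_j),\qquad \mathbf I=\sum_{j\ge1}(\theta_j\mathbf H^0+\mathbf H^0\theta_j).$$

The spaces $\mathbf E,\mathbf F^m,\mathbf I$ are $\tau$-stable.

**Lemma 1.4.** (a) *The $b_j$ commute with each other.*

(b) $\mathbf F^0=\mathbf H^0$.

(c) *The commutator of any two of the elements $a_i,d_j$ lies in $\mathbf F^1$.*

The proof is given in 2.1.

**Lemma 1.5.** (a) $\mathbf E\Delta_m\subset\Delta_m$.

(b) $\Delta_m=b_0^m\mathbf E+\sum_{j\ge1}\theta_j\Delta_m$.

The proof is given in 2.2, 2.3.

**1.6.** We deduce:

(a) *For any $u\in\mathbf H^0$ we have $u-\tau(u)\in\mathbf I$.*

By 1.5(a) and its image under $\tau$, the space $\mathbf F^1$ is an $\mathbf E$-bimodule. Now $\tau$ reverses monomials in the $a_i,d_j$, so 1.4(c) gives $(1-\tau)\mathbf E\subset\mathbf F^1$. By 1.5(b) and its image under $\tau$,

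$$\mathbf B_m\mathbf E\,\tau(\mathbf B_m)=\Delta_m\tau(\Delta_m)\subset b_0^m\mathbf Ec_0^m+\mathbf I.$$

For $e\in\mathbf E$ we have

$$(1-\tau)(b_0^mec_0^m)=b_0^m(e-\tau e)c_0^m\in\mathbf F^{m+1}.$$

Hence $(1-\tau)\mathbf F^m\subset\mathbf F^{m+1}+\mathbf I$. Since $(1-\tau)^2=2(1-\tau)$, it follows from 1.4(b) that $(1-\tau)\mathbf H^0\subset\mathbf F^m+\mathbf I$ for every $m$. All these spaces are graded, and $\mathbf F^m$ is zero in degrees $<2m$. Hence (a) holds.

## 2. Computations in the Hall algebra

**2.1.** We prove 1.4. The function $b_ib_j$ is supported on modules $M$ for which $M/XM$ and $\ker X$ lie in degree $0$. These are sums of chains $E(0,2h+1)$, so they are self-dual. Thus $b_ib_j=(b_ib_j)^*=b_jb_i$, which is 1.4(a).

By 1.1(a) we have the following triangularity.

(a) *A product $[M_1]\cdots[M_r]$ is a positive multiple of $[\bigoplus M_i]$ plus a combination of elements $[M]$ with $\rho(M)>\rho(\bigoplus M_i)$.*

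A nilpotent module with $\dim M_0=\dim M_1$ has as many summands $E(0,\text{odd})$ as summands $E(1,\text{odd})$. Hence 1.4(b) follows from (a) by descending induction on $\rho$ in each degree.

Let $\mathbf P\subset\mathbf H^0$ be the span of the $[M]$ for which $M$ has at most two indecomposable summands. It contains each $b_ic_j$ and each product $xy$ of two of the $a_i,d_j$. By the same induction, $\mathbf P$ is spanned by the $b_ic_j$ and by certain $[M]$ whose summands all have even length. The latter are fixed by $\tau$, so $(1-\tau)\mathbf P\subset\mathbf F^1$. Since $xy-yx=(1-\tau)(xy)$, we obtain 1.4(c).

**2.2.** Let $a(z)=\sum_{j\ge0}a_jz^j$, and define $b(z),d(z)$ in the same way. We show:

$$(z-w)\,a(z)b(w)=(tz-w)\,b(w)a(z)+(1-t)z\,b(z)a(w),\tag{a}$$

$$(z-w)\,d(z)b(w)=(qz-w)\,b(w)d(z)+(1-q)z\,b(z)d(w).\tag{b}$$

By Riedtmann's formula [R], $[M'][M]$ is $|\operatorname{Hom}(M',M)|^{-1}$ times the sum, over $\operatorname{Ext}^1(M',M)$, of the classes $[\,\cdot\,]$ of the middle terms. For $M'=E(0,l)$, the groups Hom and Ext are the kernel and cokernel of $X^l:M_0\to M_l$. Suppose that $\dim M_0=\dim M_l$. Then $[E(0,l)][M]$ is the average of $[M(y)]$ over $y\in M_l$, where $M(y)$ is obtained from $M$ by adjoining $e$ of degree $0$ with $X^le=y$.

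Fix $N\ge0$. For $0\le h\le N$ we set $j=N-h$ and

$$P_h=a_hb_j,\qquad Q_h=b_ja_h,\qquad m_h=[E(0,2h)\oplus E(0,2j+1)].$$

Let $P_{N+1}=Q_{N+1}=m_{N+1}=0$.

For $P_h$ we take $M=E(0,2j+1)$. The extension is non-split exactly when $y=X^{2i}f$ for a generator $f$ of $M$ and some $i<\mu:=\min(h,j+1)$. A given $i$ occurs with probability $(1-t)t^i$. Replacing $f$ by $f-X^{2h-2i}e$ shows that $[M(y)]=m_i$.

For $Q_h$ we take $M=E(0,2h)$. The non-split cases are $y=X^{2i+1}f$ with $i<\nu:=\min(h,j)$. Replacing $f$ by $f-X^{2j-2i}e$ shows that $[M(y)]=m_{N-i}$. Thus

$$P_h=(1-t)\sum_{i<\mu}t^im_i+t^\mu m_h,\qquad Q_h=(1-t)\sum_{i<\nu}t^im_{N-i}+t^\nu m_h.$$

Now (a) is clear for $z=0$. Its coefficient of $z^{h+1}w^j$ reads

$$P_h-P_{h+1}=tQ_h-Q_{h+1}+(1-t)Q_j.$$

If $h<j$, both sides equal $t^{h+1}(m_h-m_{h+1})$. If $h\ge j$, both sides equal $(1-t)t^jm_j+t^{j+1}m_h-t^jm_{h+1}$. So (a) holds.

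Applying $*$ to (a), and then interchanging $z$ and $w$, we get

$$(z-w)\,b(w)d(z)=(tz-w)\,d(z)b(w)+(1-t)z\,d(w)b(z),$$

$$(w-z)\,b(z)d(w)=(tw-z)\,d(w)b(z)+(1-t)w\,d(z)b(w).$$

We multiply the first equality by $qz-w$ and the second by $(q-1)z$, add them, and divide by $z-w$. This gives (b).

Comparing coefficients in (a), (b), we see that $a_hb_j$ and $d_hb_j$ lie in $\mathbf B_1\mathbf E$. This proves 1.5(a).

**2.3.** We prove 1.5(b). We may assume that $m\ge1$. Let $\mathbf E_+$ be the part of $\mathbf E$ of positive degree. The space $\Delta_m$ lies in degrees $m+2r$ with $r\ge0$, and its part of degree $m$ is $\mathbf Cb_0^m$. By induction on the degree it is enough to show:

(a) *Let $r>0$. Let $\psi$ be a linear form on $\Delta_m$ which is zero outside degree $m+2r$ and which kills $\Delta_m\mathbf E_+$ and all $\theta_j\Delta_m$. Then $\psi=0$.*

Let $\Psi(w_1,\dots,w_m)=\psi(b(w_1)\cdots b(w_m))$. By 1.4(a) this is a symmetric homogeneous polynomial of degree $r$. It determines $\psi$. Assume that $\Psi\ne0$.

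We order the Laurent monomials in $w_0,\dots,w_m$ lexicographically, with $w_0>w_1>\dots>w_m$. A non-zero rational function then has a leading term, the quotient of the leading terms of its numerator and denominator. We say that $f$ has *limit* $\gamma\in\mathbf C$ if $f-\gamma$ is zero or has leading monomial $<1$. Limits respect sums and products. We scale $\psi$ so that $\Psi$ has leading coefficient $1$.

By 2.2(a), for $i\ne l$ we have

$$a(w_i)b(w_l)=f\,b(w_l)a(w_i)+g\,b(w_i)a(w_l),$$

where $(f,g)$ has limit $(t,1-t)$ if $i<l$ and limit $(1,0)$ if $i>l$. Using this $m$ times, we obtain

$$a(w_0)\,b(w_m)\cdots b(w_1)=\sum_{i=0}^m\alpha_i\Big(\prod_{l\ne i}b(w_l)\Big)a(w_i).$$

Here $\alpha_0$ has limit $t^m$, and $\alpha_i$ has limit $(1-t)t^{m-i}$ for $i\ge1$. Indeed, in the limit no further exchange of variables occurs after the first one. The same formula holds for $d$, with coefficients $\delta_i$ and with $q$ in place of $t$.

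We subtract the two formulas and apply $\psi$. The assumptions on $\psi$ give

$$\sum_{i=0}^m(\alpha_i-\delta_i)\,\Psi(w_0,\dots,\widehat{w_i},\dots,w_m)=0.\tag{b}$$

For $i\ge1$ the limit of $\alpha_i-\delta_i$ is $(1-t)t^{m-i}+(q-1)q^{m-i}>0$. Hence each term with $i\ge1$ has positive leading coefficient. Its leading monomial contains a positive power of $w_0$, since $\Psi$ is symmetric and non-constant. The term with $i=0$ has a smaller leading monomial than any of these. So the left side of (b) is non-zero. This contradiction proves (a).

## 3. Geometric preliminaries

**3.1.** Let $W$ be a vector space with a non-degenerate form $\langle\,,\rangle$. In *type C* the form is alternating and we set $\kappa=1$. In *type D* it is symmetric and split and we set $\kappa=-1$.

A *grading* is a decomposition $W=V_0\oplus V_1$ whose summands are mutually orthogonal (type C) or isotropic (type D). Let $H$ be the group of isometries preserving $V_0$ and $V_1$. It acts by conjugation on

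$$\mathfrak p=\{X\in\operatorname{End}W;\ X\text{ has degree }1,\ X^*=\kappa X\}$$

and on the set $\mathcal N$ of nilpotent elements of $\mathfrak p$. Each $X\in\mathfrak p$ makes $W$ a module.

An *exchange* is an isometry interchanging $V_0$ and $V_1$. Exchanges exist if $\dim V_0=\dim V_1$, and they then form one coset of $H$.

In 3.2 and 3.3 the ground field may have characteristic $2$ in type C. Elsewhere the characteristic is $\ne2$. A grading is then the same as an involution $s$ with $s^*=\kappa s$, where $s=(-1)^i$ on $V_i$. Multiplication by $s$ identifies $\mathfrak p$ with the odd part of the Lie algebra of the isometry group.

**3.2.** We show:

(a) *For $X\in\mathfrak p$ we have $W=L\oplus L'$, where $L,L'$ are Lagrangian submodules. Moreover $L$ is a direct sum of modules $k[X]/(P^r)$, where $P=X$, or $P=p(X^2)$ with $p$ irreducible and $p(0)\ne0$.*

The primary components of $X^2$ are mutually orthogonal, so we may assume that $P^r=0\ne P^{r-1}$ on $W$. Choose homogeneous $v,w$ with $\langle P^{r-1}v,w\rangle\ne0$. Let $L=k[X]v$ and $L'=k[X]w$.

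We have $\langle X^jv,v\rangle=0$ for all $j$. In type C this holds for odd $j$ by the grading, and for even $j$ because the form is alternating. In type D it holds for even $j$ by the grading, and for odd $j$ because $X^j$ is skew. So $L$ is isotropic, and so is $L'$.

Every non-zero graded submodule of $L$ contains $P^{r-1}v$. Hence $L\cap L'^\perp=0$, and similarly $L'\cap L^\perp=0$. Thus $L\oplus L'$ is non-degenerate, and (a) follows by induction applied to its orthogonal complement.

In (a), the module $L$ determines $(W,X)$ up to graded isometry. Hence only finitely many $H$-orbits in $\mathfrak p$ have a given characteristic polynomial of $X^2$. In type C we have $L'\cong L^*$, and replacing a summand of $L$ by its dual does not change the isometry class. By the Krull–Schmidt theorem:

(b) *In type C, the $H$-orbit of $X\in\mathcal N$ is determined by the isomorphism class of the module $W$.*

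**3.3.** Let $k$ be finite. Let $M$ be a graded space of type C over $k$, regarded as a module through a nilpotent element of $\mathfrak p$. We show:

(a) *For $u\in\mathbf H$ and $j\ge1$ we have $\sum_L(u\theta_j)(M/L)=0$, where $L$ runs over the Lagrangian submodules of $M$.*

First let $u=1$. We may assume that some $M/L$ is a chain of length $2j$. Then $L\cong(M/L)^*$ is a chain too, so $M$ has at most two indecomposable summands. By 3.2(a), $M\cong E(0,2j)\oplus E(1,2j)$. By 3.2(b), $M$ is isometric to $\sigma M$. Since $\sigma\theta_j=-\theta_j$, the sum is zero.

In general the sum equals

$$\sum_{P\supset P^\perp}u(M/P)\sum_{P^\perp\subset L\subset P}\theta_j(P/L).$$

The inner sum is zero by the first case, applied to $P/P^\perp$.

**3.4.** Let $s,s'$ be two gradings of $W$. We set $A=(s-s')/2$ and $B=(s+s')/2$. Then

$$A^2+B^2=1,\qquad AB=-BA,\qquad Bs=s'B,\qquad Bs'=sB.$$

The *flip* $(s,s')\mapsto(s',s)$ fixes $B$ and changes the sign of $A$.

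(a) *The pairs for which $B$ is invertible and has a given characteristic polynomial form finitely many orbits under the isometry group. Each orbit is stable under the flip.*

Indeed, $T=AB^{-1}$ is skew and anticommutes with $s$, and $1-T^2=B^{-2}$. Hence $X=sT$ lies in the space $\mathfrak p$ defined by $s$, and $X^2=B^{-2}-1$. The pair is recovered from $(s,X)$ through $B=(1+T)^{-1}s$. This gives the finiteness, by 3.2. It also shows that $L,L'$ in 3.2(a) are stable under $s,s'$. The map equal to $B$ on $L$ and to $\kappa B^{-1}$ on $L'$ is an isometry carrying $(s,s')$ to $(s',s)$.

(b) *The pairs for which $B$ is nilpotent correspond bijectively to the pairs $(\epsilon,B)$, where $\epsilon$ is a grading and $B$ lies in the nilpotent cone $\mathcal N$ defined by $\epsilon$. The flip changes the sign of $\epsilon$.*

Here $\epsilon=A(1-B^2)^{-1/2}$, defined by the binomial series.

On $B^iW/B^{i+1}W$ we have $s=\epsilon$ and $s'=-\epsilon$. So in (b), the $1$-eigenspaces of $s$ and $s'$ have equal dimension if and only if the two eigenspaces of $\epsilon$ do.

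For an arbitrary pair, $W$ is an orthogonal sum $W^{nil}\oplus W^{inv}$ of subspaces as in (b) and (a). On $W^{inv}$ the involutions $s,s'$ are conjugate. Hence:

(c) *If $s,s'$ are conjugate, then the two eigenspaces of $\epsilon$ on $W^{nil}$ have equal dimension.*

**3.5.** Let a $\sigma$-compact totally disconnected locally compact group $\Gamma$ act with finitely many orbits on a totally disconnected locally compact space. The orbits are locally closed, and an invariant distribution on one orbit is a multiple of a positive measure. We recall a standard consequence [GK].

(a) *Let $g$ be a homeomorphism which normalizes the action and preserves every orbit, and whose square acts as an element of $\Gamma$. Then $g$ fixes every invariant distribution $\xi$.*

Otherwise, restrict $\xi-g\xi$ to an orbit which is open in its support. We obtain a non-zero positive measure which $g$ carries to its negative. This is impossible.

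## 4. Invariant distributions

**Theorem 4.1.** *Let $F$ be non-archimedean. Let $W$ be a graded space over $F$ of type C or D with $\dim V_0=\dim V_1$. Then every $H$-invariant distribution on $\mathcal N$ is fixed by the exchanges.*

Type C is proved in 4.2–4.4, and type D in 4.5, 4.6. In 4.2–4.5 we assume that $W$ has type C and that $\dim V_0=\dim V_1=2n$.

**4.2.** Let $\mathfrak o$ be the ring of integers of $F$, $\varpi$ a prime element, and $k$ the residue field. For a lattice $\Lambda\subset W$ let $\Lambda^\#$ be the dual lattice. An *edge* is a pair $e=(\Lambda,\Lambda')$ of graded lattices with

$$\Lambda^\#=\Lambda,\qquad\Lambda'^\#=\varpi^{-1}\Lambda',\qquad\varpi\Lambda\subset\Lambda'\subset\Lambda.$$

For fixed $\Lambda$, the possible $\Lambda'$ correspond to the graded Lagrangian subspaces of $\Lambda/\varpi\Lambda$. The group $H$ acts transitively on the edges.

For $u\in\mathbf H^0$ we define $\Phi_e(u)\in\mathcal S(\mathcal N)$ by

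$$\Phi_e(u)(X)=\begin{cases}u(\Lambda/\Lambda')&\text{if }X\Lambda\subset\Lambda\text{ and }X\Lambda'\subset\Lambda',\\ 0&\text{otherwise.}\end{cases}$$

Here $\Lambda/\Lambda'$ is a module through $X$. For an $H$-invariant distribution $\xi$ on $\mathcal N$ we set $\xi^\natural(u)=\xi(\Phi_e(u))$. This is independent of $e$. We show:

(a) $\xi^\natural(u\theta_j)=0$;

(b) $\xi^\natural(u^*)=\xi^\natural(u)$.

By 3.3(a), the sum of the functions $\Phi_e(u\theta_j)$ over the edges with a fixed $\Lambda$ is zero. This gives (a).

Let $g$ be a similitude of $W$ with multiplier $\varpi$ which preserves $V_0,V_1$. We have $\varpi^{-1}g^2\in H$, and $g$ preserves each orbit in $\mathcal N$ by 3.2(b). By 3.5(a), $g$ fixes $\xi$. Now $e'=(\varpi^{-1}g\Lambda',g\Lambda)$ is an edge, and $\varpi^{-1}\Lambda'/\Lambda=\Lambda'^\#/\Lambda^\#$ is dual to $\Lambda/\Lambda'$. Hence

$$\Phi_{e'}(u)(gXg^{-1})=\Phi_e(u^*)(X).$$

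This gives (b). Since $\theta_j^*=-\theta_j$, we deduce from (a), (b) that

(c) $\xi^\natural(\mathbf I)=0$.

**4.3.** We show:

(a) *If $\xi\ne0$, then $\xi^\natural\ne0$.*

Choose an orbit $\mathcal O$ in the support of $\xi$ on which $\rho$ is maximal. By 3.2(b), the open set

$$U=\{X\in\mathcal N;\ r_{ij}(X)\ge r_{ij}(\mathcal O)\text{ for all }i,j\}$$

meets the support exactly in $\mathcal O$. So $\xi|_U$ is a non-zero multiple of a positive invariant measure on $\mathcal O$.

Take $X_0\in\mathcal O$ and write $W=L\oplus L'$ as in 3.2(a). Let $L_{\mathfrak o}$ be the lattice spanned by the standard bases of the chains in $L$. Let $L'_{\mathfrak o}\subset L'$ be its dual, and let $E=L_{\mathfrak o}/\varpi L_{\mathfrak o}$. For the edge

$$e=(L_{\mathfrak o}\oplus L'_{\mathfrak o},\ \varpi L_{\mathfrak o}\oplus L'_{\mathfrak o}),$$

the function $\Phi_e([E])$ is non-negative, and it is positive at $X_0$.

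If $\Phi_e([E])(X)\ne0$, then $\Lambda/\varpi\Lambda$ is an extension of $E$ by $E^*$. Ranks do not increase under reduction modulo $\varpi$. Hence 1.1(a) gives

$$r_{ij}(X)\ge r_{ij}(E)+r_{ij}(E^*)=r_{ij}(\mathcal O).$$

So $\Phi_e([E])$ is supported in $U$, and $\xi^\natural([E])\ne0$.

**4.4.** Let $g$ be an exchange. Replacing $\xi$ by $\xi-g\xi$, we may assume that $g\xi=-\xi$, and we must show that $\xi=0$.

We have $\Phi_{ge}(u)(gXg^{-1})=\Phi_e(\sigma u)(X)$, so $\xi^\natural\circ\sigma=-\xi^\natural$. By 4.2(b), $\xi^\natural\circ\tau=-\xi^\natural$. On the other hand, 4.2(c) and 1.6(a) give $\xi^\natural\circ\tau=\xi^\natural$. Thus $\xi^\natural=0$, and $\xi=0$ by 4.3(a). This proves 4.1 in type C.

**4.5.** Let $\mathcal N_r$ be the set of $X\in\mathcal N$ whose restriction to $V_0$ has rank $r$. Define $\mathcal N_{\le r}$ and $\mathcal N_{<r}$ similarly. We show:

(a) *If $n$ is large compared with $r$, then every $H$-invariant distribution on $\mathcal N_r$ is fixed by the exchanges.*

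By 4.4 it suffices to extend the distribution invariantly to the closed set $\mathcal N_{\le r}$. For this it suffices to prove that the connecting map in smooth homology

$$H_1(H,\mathcal S(\mathcal N_{<r}))\longrightarrow H_0(H,\mathcal S(\mathcal N_r))\tag{b}$$

is zero. This map commutes with the dilation $z:X\mapsto\varpi^2X$.

Let $\mathcal O\subset\mathcal N_{r'}$, $r'\le r$, be the orbit of $X$. By 3.2(a) there is a cocharacter $\iota$ of $H$ which acts on each chain of length $l$ with weights $1-l,3-l,\dots,l-1$, starting from the generator. Then $X$ has weight $2$, and the endomorphisms of the module $W$ have weights $\ge0$. So the stabilizer of $X$ is $H_X=R\ltimes U$, where $R$ centralizes $\iota$ and $U$ is unipotent. Let $w(\mathcal O)$ be the sum of the weights of $\iota$ on $\operatorname{Lie}U$.

The group $U$ is an increasing union of compact subgroups. Hence Shapiro's lemma (see [BW, Ch. X]) gives

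$$H_i(H,\mathcal S(\mathcal O))=H_i(H_X,\delta)=H_i(R,\delta),$$

where $\delta$ is a modulus character. On $\mathcal O=H/H_X$, the map $z$ is right translation by $\iota(\varpi)$. This element centralizes $R$ and multiplies the Haar measure of $U$ by $q^{-w(\mathcal O)}$. So $z$ acts on these groups by the scalar $q^{\pm w(\mathcal O)}$, with a sign independent of $\mathcal O$.

Write $W=W'\perp W''$, where $W''$ is the sum of the chains of length $1$. The lengths $l$ of the other chains satisfy $\sum(l-1)=2r'$, so $\dim W'\le4r$. The Lie algebra of $H_X$ is the sum of three parts:

- the part attached to $W'$, whose contribution to $w(\mathcal O)$ is bounded in terms of $r$;
- the part attached to $W''$, which has weight $0$;
- the space of graded maps $W''\to W'\cap\ker X$.

A chain of length $l$ has kernel of weight $l-1$, and each graded piece of $W''$ has dimension between $2n-4r$ and $2n$. Hence $w(\mathcal O)-4nr'$ is bounded in terms of $r$ alone.

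We now filter both sides of (b) by orbits. For large $n$ they are annihilated by relatively prime polynomials in $z$. Hence (b) is zero, and (a) follows.

**4.6.** We prove 4.1 for a space of type D and dimension $2r$. For this space, $\mathfrak p$ is the space $\mathfrak q$ of pairs $(P,Q)$ of alternating $r\times r$ matrices. The group $GL_r(F)$ acts by $(P,Q)\mapsto({}^tgPg,\,g^{-1}Q\,{}^tg^{-1})$. A pair is nilpotent when $PQ$ is nilpotent, and an exchange acts by $(P,Q)\mapsto(Q,P)$.

Let $V$ be a symplectic space of dimension $2n$, with $n$ large, and let $W=V\oplus V$, of type C. Let $\Omega$ be the set of pairs $(u,w)$ of linearly independent $r$-tuples in $V$. It carries commuting actions of $H=Sp(V)\times Sp(V)$ and of $GL_r(F)$, the latter by $(u,w)\mapsto(ug,\,w\,{}^tg^{-1})$. We use two maps.

The first map sends $(u,w)$ to the element of $\mathfrak p$ given on $V_0$ by $v\mapsto\sum\langle u_i,v\rangle w_i$. It is a principal $GL_r(F)$-bundle over the set of elements of rank $r$.

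The second map $\gamma:\Omega\to\mathfrak q$ takes the two Gram matrices. It is a surjective submersion. The actions preserve the additive Haar measures on $\Omega$ and $\mathfrak q$. Hence integration over the fibres is an $H$-invariant, $GL_r(F)$-equivariant surjection $\gamma_!:\mathcal S(\Omega)\to\mathcal S(\mathfrak q)$.

The two images of $(u,w)$ are nilpotent simultaneously. The map $(u,w)\mapsto(w,u)$ induces an exchange on each of them.

Now let $\eta$ be an invariant distribution on the nilpotent cone of $\mathfrak q$. Then $\eta\circ\gamma_!$ descends to an $H$-invariant distribution on $\mathcal N_r$. By 4.5(a) it is fixed by the exchanges. Since $\gamma_!$ is surjective, so is $\eta$. Theorem 4.1 is proved.

**Theorem 4.7.** *Let $F=\mathbf R$ or $\mathbf C$.*

(a) *Let $W$ be graded of type C or D. Every $H$-invariant tempered distribution on $\mathfrak p$ is fixed by any similitude $g$ with $gsg^{-1}=\pm s$.*

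(b) *Let $W$ be symplectic. Every $Sp(W)$-invariant tempered distribution on the space of self-adjoint operators is fixed by any similitude.*

We prove (a) in 4.8, 4.9. The proof of (b) is the same as in type C, with $s$ omitted.

**4.8.** Choose a homogeneous basis of $W$ whose Gram matrix is a signed permutation matrix. It makes $W$ a real Euclidean space. Transposes and traces will refer to this real structure.

The scalar product is $\operatorname{Re}\langle v,Jw\rangle$ for an orthogonal map $J$, which is conjugate linear if $F=\mathbf C$. We have $J^2=-\kappa$ and $Js=\kappa sJ$. Let $I=\sqrt{-1}$ if $F=\mathbf C$, and $I=1$ if $F=\mathbf R$. The group $K$ of orthogonal elements of $H$ is the centralizer of $s,J,I$ in the Euclidean orthogonal group.

For $X\in\mathfrak p$ we set $Y={}^tX$. Then $JX=\kappa YJ$ and $JY=\kappa XJ$. Let $\mathfrak a$ be the ideal of polynomials on the real space $\mathfrak p$ generated by the matrix entries of $[X,Y]$. We show:

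(a) *Modulo $\mathfrak a$, every $K$-invariant polynomial is a polynomial in the functions $\operatorname{tr}(I^\gamma X^iY^j)$.*

The orbit of $(s,J,I)$ under the orthogonal group is compact. So a $K$-invariant polynomial extends to an orthogonally invariant polynomial in $(s,J,I,X)$. By the first fundamental theorem [P], it is a polynomial in traces of words in $s,J,I,X,Y$. Modulo $\mathfrak a$, these traces are $\pm\operatorname{tr}(s^\alpha J^\beta I^\gamma X^iY^j)$ with $\alpha,\beta,\gamma\in\{0,1\}$.

Suppose that $\beta=1$. If $F=\mathbf C$, the operator is conjugate linear and its trace is zero. If $F=\mathbf R$, moving each $Y$ cyclically past $s^\alpha J$ gives $\pm\operatorname{tr}(s^\alpha JX^{i+j})$. In type C this is zero, because $s^\alpha J$ is skew and $X^{i+j}$ is self-adjoint. In type D, $s^\alpha J$ is self-adjoint of degree $1$, while $X^{i+j}$ is either skew or of degree $0$, so the trace is again zero.

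Suppose that $\beta=0$, $\alpha=1$ and $i+j>0$. Moving one letter cyclically past $s$ shows that the trace is congruent to its own negative, so it lies in $\mathfrak a$. For $i=j=0$ the trace is a constant. Hence (a) holds.

**4.9.** The group of similitudes in 4.7(a) is stable under transposition, and its identity component lies in $F^*H$. So we may assume that $g$ is orthogonal. It then fixes the functions in 4.8(a). Since $g^2\in F^*H$, it suffices to show that an invariant tempered distribution $\xi$ with $g\xi=-\xi$ is zero.

For a polynomial $P$ let $\lambda(P)=\xi(Pe^{-\operatorname{tr}XY})$. These test functions are dense in the Schwartz space. So if $\xi\ne0$, there is a smallest degree $N$ in which $\lambda\ne0$.

An element $Z\in\operatorname{Lie}H$ defines a linear vector field on $\mathfrak p$. If $Z={}^tZ$, the invariance of $\xi$ gives

$$\lambda(Z\cdot P)=2\lambda\big(\operatorname{tr}(Z[X,Y])\,P\big).$$

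Here $Z\cdot P$ has the same degree as $P$. Since $[X,Y]$ is itself a symmetric element of $\operatorname{Lie}H$, the quadrics $\operatorname{tr}(Z[X,Y])$ generate $\mathfrak a$. Hence $\lambda$ kills the part of $\mathfrak a$ of degree $N$.

By averaging over $K$ and using 4.8(a), we see that $\lambda$ is non-zero on some $g$-invariant polynomial. This contradicts $g\xi=-\xi$. Theorem 4.7 is proved.

## 5. Multiplicity one

**5.1.** Let $(G,H)$ be as in the Introduction. Thus $G$ is the isometry group of a space $W$, and $H$ is the stabilizer of a grading. Let $\mathcal X=G/H$ be the conjugacy class of this grading. The group $\tilde G=G\times\mathbf Z/2$ acts on $\mathcal X\times\mathcal X$, the second factor by the flip. Let $\chi$ be the sign character of that factor. In 5.2 and 5.3 we show:

(a) *There is no non-zero $(\tilde G,\chi)$-equivariant distribution on $\mathcal X\times\mathcal X$.*

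For archimedean $F$ we mean Schwartz distributions.

**5.2.** Let $F$ be non-archimedean. By Bernstein's localization principle [B, 1.4], it suffices to consider the set $\mathcal Y$ of pairs for which $B$ has a fixed characteristic polynomial.

To such a pair we attach the triple formed by $W^{inv}$ and the two eigenspaces of $\epsilon$ on $W^{nil}$. By 3.4(c) and Witt's theorem, these triples form one $G$-orbit, and its stabilizers are unimodular. By Frobenius descent [B, 1.5], we may replace $\mathcal Y$ by the fibre over one triple, and $\tilde G$ by the stabilizer of that triple.

By 3.4(b) the fibre is $\mathcal N\times\mathcal Y'$. Here $\mathcal N$ is the nilpotent cone of the graded space $W^{nil}$, and $\mathcal Y'$ is a set of pairs on $W^{inv}$. The stabilizer in $G$ is $H'\times G'$, where $H'$ is the group of graded isometries of $W^{nil}$ and $G'$ is the isometry group of $W^{inv}$. The other coset of the stabilizer contains an element acting as an exchange on $\mathcal N$ and as the flip on $\mathcal Y'$.

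By 4.1 the exchange acts trivially on the coinvariants $\mathcal S(\mathcal N)_{H'}$. By 3.4(a) and 3.5(a), the flip acts trivially on $\mathcal S(\mathcal Y')_{G'}$. So our element acts trivially on their tensor product $\mathcal S(\mathcal N\times\mathcal Y')_{H'\times G'}$. This proves 5.1(a).

**5.3.** Let $F$ be archimedean. We use [AG1, Theorem 3.1.1], which states the following. Let a reductive group act on a smooth affine variety, and let $\chi$ be a character of its group of $F$-points. Suppose that at every $F$-point with closed orbit, the normal space to the orbit carries no non-zero tempered distribution which is $\chi$-equivariant for the stabilizer. Then the $F$-points of the variety carry no non-zero $\chi$-equivariant Schwartz distribution.

Let $(s,s')$ have closed orbit. Then $W$ is semisimple under $s,s'$, see [P]. By 3.4 there is $g\in G$ interchanging $s$ and $s'$. The trace form identifies the normal space with

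$$\{Z\in\operatorname{Lie}G;\ sZ=-Zs,\ s'Z=-Zs'\}.$$

The element $(g,\text{flip})$ acts on it by $Z\mapsto-gZg^{-1}$.

We decompose $W$ according to the irreducible factors of the minimal polynomial of $B^2$. The normal space, the stabilizer in $G$ and the element $g$ decompose accordingly. Products of test functions span a dense subspace. So it suffices to show, for each summand, that invariant tempered distributions are fixed by $(g,\text{flip})$. There are three cases.

(i) $B=0$. The map $Z\mapsto sZ$ identifies the normal space with $\mathfrak p$, and $(g,\text{flip})$ acts as the exchange $g$. We apply 4.7(a).

(ii) $A=0$. Under the same identification, $(g,\text{flip})$ acts as conjugation by the similitude $sg$. We apply 4.7(a).

(iii) $A$ and $B$ are invertible. Then $E=F[B^2]$ is a field. Restriction to $U=\ker(s-1)$ identifies the commutant of $s,s'$ with $\operatorname{End}_EU$, since $T=AB^{-1}$ is invertible of degree $1$.

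The space $U$ has a symplectic form, namely $\langle x,y\rangle$ in type C and $\langle Tx,y\rangle$ in type D. It is the trace of an $E$-bilinear symplectic form, and the stabilizer is $Sp_E(U)$. The map $Z\mapsto ABZ$ identifies the normal space with the self-adjoint part of the commutant.

On this space $(g,\text{flip})$ acts as conjugation by $g$, hence as conjugation by $u=B^{-1}g$. The element $u$ lies in the commutant and satisfies $u^*u=\kappa B^{-2}\in E^*$. So it is a similitude of $U$, and we apply 4.7(b) over $E$.

This completes the proof of 5.1(a).

**5.4.** By Frobenius descent, 5.1(a) says that every $H$-biinvariant distribution on $G$ is fixed by $g\mapsto g^{-1}$. The criterion of Gelfand and Kazhdan ([GK], [Pr], and [AGS] for archimedean $F$) then gives

$$\dim\operatorname{Hom}_H(\pi,\mathbf C)\cdot\dim\operatorname{Hom}_H(\pi^\vee,\mathbf C)\le1$$

for every irreducible $\pi$, where $\pi^\vee$ is the contragredient.

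In type D we have $\pi^\vee\cong\pi$. In type C, $\pi^\vee$ is the conjugate of $\pi$ by a similitude with multiplier $-1$, and we may choose this similitude to normalize $H$. These facts are in [MVW, Ch. 4]. For archimedean $F$ they follow from the conjugacy statement proved there and Harish-Chandra's regularity theorem for characters.

Hence the two factors above are equal, and each is at most $1$. The theorem is proved.

## References

[A] A. Aizenbud, *A partial analog of the integrability theorem for distributions on $p$-adic spaces and applications*, Israel J. Math. 193 (2013).

[AG1] A. Aizenbud and D. Gourevitch, *Generalized Harish-Chandra descent, Gelfand pairs, and an Archimedean analog of Jacquet–Rallis's theorem*, Duke Math. J. 149 (2009).

[AG2] A. Aizenbud and D. Gourevitch, *Some regular symmetric pairs*, Trans. Amer. Math. Soc. 362 (2010).

[AGS] A. Aizenbud, D. Gourevitch and E. Sayag, *$(GL_{n+1}(F),GL_n(F))$ is a Gelfand pair for any local field $F$*, Compos. Math. 144 (2008).

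[BM] D. Barbasch and A. Moy, *Local character expansions*, Ann. Sci. École Norm. Sup. 30 (1997).

[B] J. Bernstein, *$P$-invariant distributions on $GL(N)$ and the classification of unitary representations of $GL(N)$*, Lecture Notes in Math. 1041, Springer, 1984.

[BW] A. Borel and N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., Amer. Math. Soc., 2000.

[D] S. DeBacker, *Homogeneity results for invariant distributions of a reductive $p$-adic group*, Ann. Sci. École Norm. Sup. 35 (2002).

[E] N. Enomoto, *A quiver construction of symmetric crystals*, Int. Math. Res. Not. (2009).

[GK] I. M. Gelfand and D. Kazhdan, *Representations of the group $GL(n,K)$ where $K$ is a local field*, in: Lie groups and their representations, Halsted, 1975.

[H] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989).

[JR] H. Jacquet and S. Rallis, *Uniqueness of linear periods*, Compos. Math. 102 (1996).

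[KP] H. Kraft and C. Procesi, *On the geometry of conjugacy classes in classical groups*, Comment. Math. Helv. 57 (1982).

[L] G. Lusztig, *Graded Lie algebras and intersection cohomology*, in: Representation theory of algebraic groups and quantum groups, Progr. Math. 284, Birkhäuser, 2010.

[MVW] C. Mœglin, M.-F. Vignéras and J.-L. Waldspurger, *Correspondances de Howe sur un corps $p$-adique*, Lecture Notes in Math. 1291, Springer, 1987.

[Pr] D. Prasad, *Trilinear forms for representations of $GL(2)$ and local $\epsilon$-factors*, Compos. Math. 75 (1990).

[P] C. Procesi, *The invariant theory of $n\times n$ matrices*, Adv. Math. 19 (1976).

[R] C. Riedtmann, *Lie algebras generated by indecomposables*, J. Algebra 170 (1994).

[Ri] C. M. Ringel, *The composition algebra of a cyclic quiver*, Proc. London Math. Soc. 66 (1993).

[Ru] R. Rubio, *On the Gelfand property for complex symmetric pairs*, Trans. Amer. Math. Soc. 375 (2022).

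[Y] M. B. Young, *The Hall module of an exact category with duality*, J. Algebra 446 (2016).

[Z] L. Zhang, *Gelfand pairs $(Sp_{4n}(F),Sp_{2n}(E))$*, J. Number Theory 130 (2010).
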